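\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kb}{{\overline{k}}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\ab}{{\operatorname{ab}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
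\newtheorem{defn}[lemma]{Definition}
\newtheorem{constr}[lemma]{Construction}
\theoremstyle{remark}
\newtheorem{rema}[lemma]{Remark}

\begin{document}

\title{Rationally connected varieties over perfectoid fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth projective rationally connected variety over a
perfectoid field of characteristic zero has a point over a tamely ramified
extension. This settles the $C_1$-conjecture of Lang, Manin and Koll\'ar for
$\QQ_p^\nr(p^{1/\infty})$, for every $p$ and in every dimension, and gives
zero-cycles of degree one over $\QQ_p^\ab$.

The method also applies to finite residue fields. For example, every
geometrically stably rational smooth projective variety over $\QQ_p$ has a
point over $\QQ_p(p^{1/n})$ for some $n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

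\textbf{Background.} A field is $C_1$ if every hypersurface of degree at most
$n$ in $\PP^n$ has a rational point. The $C_1$-conjecture predicts that over
such a field, every smooth projective separably rationally connected variety
has a rational point. It is known for finite fields, \cite{Esn03}, and for
function fields of curves over algebraically closed fields, \cite{GHS03},
\cite{dJS03}.

The remaining classical source of $C_1$-fields is Lang's theorem that
$\QQ_p^\nr$, and hence each of its algebraic extensions, is $C_1$. Here the
known general results require $p$ to be large. Duesler and Knecht find points
over $\QQ_p^\nr$ when $p$ is large in terms of the Hilbert polynomial,
\cite{DK17}, see also \cite{Pie}. Esnault, Levine and Wittenberg show that the
index of a rationally connected variety $X$ over $\QQ_p^\nr$ is a power of $p$,
and is $1$ if $p > \dim X + 1$, \cite{ELW15}. For small $p$ one has to deal
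with wild inertia.

\textbf{The current work.} We show that over a perfectoid field, wild inertia
gives no obstruction. Call a valued field \emph{pre-perfectoid} if it has
characteristic zero, is henselian of rank one, and has perfectoid completion.
We write $p$ for its residue characteristic. Algebraic extensions of
pre-perfectoid fields are pre-perfectoid.

\begin{mainthm} \label{thm:A}
Let $K$ be a pre-perfectoid field and $X$ a smooth projective rationally
connected $K$-variety. Then $X$ has a point over a finite tamely ramified
extension of $K$. In particular, $X(K) \neq \varnothing$ if $K$ has divisible
value group and algebraically closed residue field.
\end{mainthm}

The next statement involves the geometric torsion order $\Tor(X)$, recalled
below. It equals $1$ if $X$ is geometrically stably rational.

\begin{mainthm} \label{thm:B}
Let $K$ be a pre-perfectoid field with divisible value group and residue field
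algebraic over $\FF_p$. Let $X$ be a smooth projective rationally connected
$K$-variety.
\begin{enumerate}
 \item $X$ has a zero-cycle of degree one.
 \item If $p \nmid \Tor(X)$, then $X(K) \neq \varnothing$.
\end{enumerate}
\end{mainthm}

In the following, $p^{1/\infty}$ is a compatible system of $n$th roots of $p$,
for all $n \geq 1$.

\begin{maincor} \label{cor:C}
Let $p$ be any prime.
\begin{enumerate}
 \item The $C_1$-conjecture holds for $\QQ_p^\nr(p^{1/\infty})$, for the
 maximal tame extension of $\QQ_p^\ab$, and for all their algebraic extensions.
 \item Every smooth projective rationally connected variety over $\QQ_p^\ab$
 has a zero-cycle of degree one.
 \item Every geometrically stably rational smooth projective variety over
 $\QQ_p$ has a point over $\QQ_p(p^{1/n})$ for some $n$.
\end{enumerate}
\end{maincor}

\textbf{What remains open.} We do not prove the conjecture for $\QQ_p^\nr$
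itself, and over $\QQ_p^\ab$ we obtain only a zero-cycle. Nor do we know how to
remove the condition on $\Tor(X)$ from Theorem~\ref{thm:B}(2).
Remark~\ref{rema:limits} explains where the method stops.

\textbf{Definitions.} Let $X$ be a smooth projective geometrically connected
variety over a field $K$ with algebraic closure $C$. Put $E = C(X)$, let
$\eta \in X(E)$ be the generic point, and choose $x_0 \in X(C)$. Then $\Tor(X)$
is the order of
\[ [\eta] - [x_0] \in CH_0(X_E). \]
It is a stable birational invariant of $X_C$, and is finite when $X$ is
rationally connected, \cite{BS83}, \cite[\S 1]{CL17}. This finiteness is our
only use of rational connectedness, so Theorems~\ref{thm:A} and~\ref{thm:B}
hold whenever $\Tor(X) < \infty$.

From now on $K$ is pre-perfectoid with residue field $k$, which is perfect. We
write $\OO$ for the valuation ring of $C$, $\kb$ for its residue field, and
$G_K = \Gal(C/K)$. Cohomology with finite coefficients is \'etale cohomology,
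and $\Lambda$ denotes $\ZZ/p^n$ for some $n \geq 1$.

A projective $\kb$-scheme $V$ is \emph{acyclic} if $H^0(V,\FF_p) = \FF_p$ and
$H^i(V,\FF_p) = 0$ for $i > 0$. A morphism of projective $\kb$-schemes is
\emph{acyclic} if its fibres over closed points are. By proper base change and
constructibility, an acyclic morphism induces isomorphisms on
$H^*(-,\Lambda)$, and acyclic morphisms are stable under base change and
composition. Finite bijective morphisms are acyclic, and we use them to
identify cohomology groups without comment.

\textbf{Connection to other works.} The closest results are due to Kartas. He
proves the existence of rational points over algebraically maximal fields with
divisible value group and finite residue field, such as the maximal totally
ramified extensions of $\QQ_p$, \cite{Kar1}. These fields have no wild
extensions, whereas the fields in Corollary~\ref{cor:C}(1) have only wild ones.
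In \cite{Kar2} he treats perfectoid extensions of $\QQ_p^\nr$, under the
condition that they contain a finite extension depending on a bound for the
degree of the variety. Our fields do not depend on the variety.

For fields algebraic over $\QQ_p^\nr$, the argument of \cite{ELW15} would give
Theorem~\ref{thm:A} if regular models existed in mixed characteristic. We use
resolution only for varieties in characteristic zero. Its substitute is a
finite quotient of one of de Jong's towers of curves, \cite{dJ97}, as in
Berkovich's work on contractibility, \cite{Ber99}. The idea of controlling the
special fibre by zero-cycles or coniveau comes from \cite{Esn03},
\cite{BER12}, and our transfers are those of \cite{SV96}. The averaging in
Lemma~\ref{lemm:disc} is Tate's, \cite{Tat67}. It is a nonlinear form of the
Coates--Greenberg vanishing theorem for formal groups, \cite{CG96}, and is
related to Temkin's results on curves over deeply ramified fields,
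\cite[\S 6]{Tem10}.

\textbf{Outline.} Section~\ref{sec:models} shows that the modifications of a
tower of nodal curves which have acyclic fibres are cofinal.

Section~\ref{sec:cycles} passes to the limit over all modifications, and shows
that $\Tor(X)$ kills the higher cohomology of the special fibre in this limit.
By the previous section it already does so on one projective $\kb$-scheme $Z$
with a Galois action.

Section~\ref{sec:fixed} finds Galois fixed points in special fibres, and lifts
them along nodal curves. This is where we need $K$ to be perfectoid.
Section~\ref{sec:proofs} proves the theorems. The appendix contains the Smith
theory which is used throughout.

\section{Models} \label{sec:models}

\subsection{Modifications and quotients}

\begin{defn}
A \emph{model} is an integral projective flat $\OO$-scheme $S$. We write $C(S)$
for its function field, and call $S$ a model of $C(S)$. A \emph{modification}
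is a birational morphism of models. A morphism of models is \emph{acyclic} if
it is acyclic on special fibres. An \emph{$H$-model} is a model with an
$\OO$-linear action of a finite group $H$, not necessarily faithful.
\end{defn}

Taking closures of graphs shows that the models of a finitely generated field
over $C$ form a cofiltered system. In the same way, any modification of an
$H$-model is dominated by an $H$-equivariant one. A flat scheme of finite type
over a valuation ring is of finite presentation. So any finite diagram of
models descends to a diagram of flat projective schemes over a finitely
generated subring $A \subseteq \OO$.

\begin{constr} \label{cons:quot}
Let $T$ be a $\Gamma$-model and $\Gamma_0 \subseteq \Gamma$ a normal subgroup.
Descend $T$ and the action to $T_A$ over $A$, and set
\[ T/\Gamma_0 := \bigl( (T_A/\Gamma_0) \otimes_A \OO \bigr)_{\mathrm{red}}. \]
This is a $\Gamma/\Gamma_0$-model of $C(T)^{\Gamma_0}$. The morphism
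$T \to T/\Gamma_0$ is finite and surjective, and its geometric fibres are the
$\Gamma_0$-orbits. Any finite collection of $\Gamma_0$-invariant morphisms from
$T$ to other models factors through $T/\Gamma_0$ if $A$ is large enough. We
always choose $A$ accordingly.
\end{constr}

\subsection{Nodal curves}

A \emph{nodal curve} is a flat projective morphism of finite presentation whose
geometric fibres are connected curves with at worst ordinary double points.

\begin{defn}
An \emph{$H$-tower} is a sequence
$\sY_d \to \dots \to \sY_0 = \Spec \OO$ of $H$-models in which each morphism
is an equivariant nodal curve with smooth generic fibre.
\end{defn}

We use the following form of semistable reduction.

\begin{thm}[{\cite[Thm.2.4]{dJ97}, cf.~\cite[\S 1]{Tem10}}] \label{thm:curves}
Let $T \to S$ be an equivariant morphism of $H$-models whose generic fibre is a
smooth geometrically connected curve. Then there exist
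\begin{enumerate}
 \item a surjection of finite groups $\Gamma \to H$, with kernel $\Gamma_0$,
 \item a $\Gamma$-model $S_1$ and an equivariant dominant morphism $S_1 \to S$
 such that $C(S_1)/C(S)$ is Galois with group $\Gamma_0$,
 \item an equivariant nodal curve $T_1 \to S_1$, and an equivariant
 $S_1$-morphism $T_1 \to T \times_S S_1$ which is an isomorphism over the
 generic point of $S_1$.
\end{enumerate}
\end{thm}

\begin{rema}
De Jong works with excellent schemes. To get the above statement, apply his
theorem over $A$, base change to $\OO$, and choose a reduced irreducible
component $S_1$ dominating $S$. The group $\Gamma_0$ permutes these components
transitively. So the stabiliser of $S_1$ still surjects onto $H$, and we take
it as our $\Gamma$.
\end{rema}

\begin{lemma} \label{lemm:trees}
Let $g: T \to Y$ be a morphism of nodal curves over a model $S$. Suppose that
their generic fibres are smooth and that $g$ is an isomorphism between them.
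Then $g$ is acyclic.
\end{lemma}

\begin{proof}
We show that every geometric fibre of $g$ in characteristic $p$ is acyclic.
This property is insensitive to extensions of algebraically closed fields. By
approximation we can replace $S$ with an integral Noetherian scheme, and then
with the spectrum of a discrete valuation ring of its function field which
dominates a given point.

Now $T$ and $Y$ are normal surfaces, and the singularities of $Y$ are of type
$A$, hence rational. So $g_*\OO_T = \OO_Y$ and $R^1g_*\OO_T = 0$,
\cite[\S 1]{Lip69}. As the fibres of $g$ have dimension at most one, each
geometric fibre $\Phi$ is connected with $H^1(\Phi,\OO_\Phi) = 0$. The
Artin--Schreier sequence shows that $\Phi$ is acyclic.
\end{proof}

\subsection{Acyclic modifications are cofinal}

\begin{lemma} \label{lemm:step}
Let $Y \to S$ be an equivariant nodal curve of $H$-models with smooth generic
fibre, and $T \to Y$ a modification. Then there is an equivariant modification
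$S_0 \to S$ with the following property. For every equivariant modification
$S' \to S_0$, there is an acyclic equivariant modification
\[ T' \to Y \times_S S' \]
such that $T'$ dominates $T$.
\end{lemma}

\begin{proof}
We can assume that $T \to Y$ is equivariant. It is an isomorphism over the
generic point of $S$, since the generic fibre of $Y$ is a regular curve. Apply
Theorem~\ref{thm:curves} to $T \to S$, and set $S_0 = S_1/\Gamma_0$.

Given $S'$, let $S_2$ be the integral component of $S_1 \times_{S_0} S'$ which
is birational to $S_1$. It is a $\Gamma$-model, and $S_2 \to S'$ is finite and
surjective. Each geometric fibre of this morphism is a nonempty
$\Gamma_0$-stable subset of an orbit, and so is an orbit. Set
$T_2 = T_1 \times_{S_1} S_2$. This scheme and $Y \times_S S'$ are integral,
being flat with integral generic fibre over integral schemes. The morphisms
$T_2 \to T$ and
\[ T_2 \stackrel{g}{\to} Y \times_S S_2 \to Y \times_S S' \]
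are $\Gamma_0$-invariant, so they factor through the $H$-model
$T' := T_2/\Gamma_0$. We have $C(T') = C(Y)$, because
$C(T_2) = C(Y) \otimes_{C(S)} C(S_1)$.

Let $(y,s')$ be a $\kb$-point of $Y \times_S S'$. Choose $s_2$ over $s'$, and
let $I \subseteq \Gamma_0$ be its stabiliser. Up to a finite bijective
morphism, the fibre of $T'$ over $(y,s')$ is $g^{-1}(y,s_2)/I$. This is acyclic
by Lemma~\ref{lemm:trees} and Lemma~\ref{lemm:quot}.
\end{proof}

\begin{prop} \label{prop:cofinal}
Let $\sY_d \to \dots \to \sY_0$ be an $H$-tower. Every modification of $\sY_d$
is dominated by an acyclic equivariant modification $T' \to \sY_d$. For such a
modification, $T'_\kb/H \to \sY_{d,\kb}/H$ is also acyclic.
\end{prop}

\begin{proof}
We use induction on $d$. The only model of $C$ is $\Spec \OO$, which settles
$d = 0$. For $d > 0$, apply Lemma~\ref{lemm:step} to $\sY_d \to \sY_{d-1}$. By
induction we can choose $S'$ acyclic over $\sY_{d-1}$. Then both morphisms in
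\[ T' \to \sY_d \times_{\sY_{d-1}} S' \to \sY_d \]
are acyclic.

For the second assertion, let $y \in \sY_d(\kb)$ have stabiliser $H_y$. Up to a
finite bijective morphism, the fibre over the image of $y$ is $T'_y/H_y$, so
Lemma~\ref{lemm:quot} applies.
\end{proof}

\section{Zero-cycles and special fibres} \label{sec:cycles}

\begin{defn}
For a finitely generated field $F$ over $C$, set
\[ H^i_{\mathrm{sp}}(F) := \varinjlim_S H^i(S_\kb, \Lambda), \]
where $S$ runs over the models of $F$.
\end{defn}

Let $W$ be a projective $\OO$-scheme and $\beta \in H^i(W_\kb,\Lambda)$. Any
point $w \in W(F)$ extends to a morphism $S \to W$ from some model $S$ of $F$.
So we get a well-defined class $w^*\beta \in H^i_{\mathrm{sp}}(F)$. We want to
extend this operation from points to zero-cycles. Write $V^{(m)}$ for the $m$th
symmetric power of $V$.

\begin{lemma} \label{lemm:sym}
Let $V$ be a projective $\kb$-scheme and $\alpha \in H^i(V,\Lambda)$. There are
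classes $\alpha_m \in H^i(V^{(m)},\Lambda)$ with $\alpha_0 = 0$ and
$\alpha_1 = \alpha$, such that the pullback of $\alpha_{m+m'}$ to
$V^{(m)} \times V^{(m')}$ is
$\mathrm{pr}_1^*\alpha_m + \mathrm{pr}_2^*\alpha_{m'}$.
\end{lemma}

\begin{proof}
Consider the finite morphisms $q: V^m \to V^{(m)}$ and
$\pi: V \times V^{(m-1)} \to V^{(m)}$. On stalks one sees that
$\pi_*\Lambda = (q_*\Lambda)^{\mathfrak{S}_{m-1}}$ and
$\Lambda = (q_*\Lambda)^{\mathfrak{S}_m}$. Summing over
$\mathfrak{S}_m/\mathfrak{S}_{m-1}$ therefore defines a trace
$\pi_*\Lambda \to \Lambda$. At a cycle $\sum n_x[x]$, it sends a function $f$
on the support to $\sum n_xf(x)$. Define $\alpha_m$ to be the trace of
$\mathrm{pr}_1^*\alpha$.

Set $B = V^{(m)} \times V^{(m')}$. Let $J', J'' \subseteq V \times B$ be the
supports of the two universal cycles, so that $J = J' \cup J''$ is the support
of their sum. By proper base change, the three classes in the statement are the
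traces of $\mathrm{pr}_V^*\alpha$ along $J$, $J'$ and $J''$. The trace along
$J$ is the sum of the other two traces composed with restriction, since this is
an identity of morphisms of sheaves which holds on stalks.
\end{proof}

\begin{prop} \label{prop:killed}
Let $X$ be a smooth projective connected $C$-variety with $N = \Tor(X)$ finite.
Then $N \cdot H^i_{\mathrm{sp}}(C(X)) = 0$ for $i > 0$.
\end{prop}

\begin{proof}
Put $E = C(X)$, and represent a given class by
$\alpha \in H^i(\sX_\kb,\Lambda)$ for a model $\sX$ of $E$. By Hironaka's
theorem, we can refine $\sX$ so that its generic fibre is smooth. As $\Tor$ is
a birational invariant, we can assume that this generic fibre is $X$.

Since $\sX$ is flat, its symmetric powers over $\OO$ commute with base change,
\cite[XVII, 5.5.2]{SGA4}. An effective zero-cycle $z$ of degree $m$ on $X_E$ is
an $E$-point of $\sX^{(m)}$, and we set
\[ \alpha(z) := z^*\alpha_m \in H^i_{\mathrm{sp}}(E). \]
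By Lemma~\ref{lemm:sym} this is additive, so it extends to all zero-cycles.

We claim that it respects rational equivalence. Let
$W \subseteq X_E \times_E \PP^1_E$ be an integral curve dominating $\PP^1_E$.
It is finite and flat over $\PP^1_E$, say of degree $m$, so its fibres define a
morphism $w: \PP^1_E \to X^{(m)}$. We must show that
$\alpha(w(0)) = \alpha(w(\infty))$.

Choose a model $S$ of $E$, and a modification $T \to \PP^1_S$ on which $w$
extends to a morphism to $\sX^{(m)}$. By Lemma~\ref{lemm:step} with $H = 1$,
after refining $S$ and $T$ we can assume that $T \to \PP^1_S$ is acyclic. Then
$T \to S$ is acyclic too. So the pullback of $\alpha_m$ to $T_\kb$ comes from a
class $\beta$ on $S_\kb$. The generic fibre of $T \to S$ is $\PP^1_E$, and its
points $0$ and $\infty$ both lie over the tautological $E$-point of $S$. Hence
$\alpha(w(0))$ and $\alpha(w(\infty))$ both equal the image of $\beta$, which
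proves the claim.

Now $\alpha([\eta])$ is the given class. On the other hand $\alpha([x_0]) = 0$,
since it is pulled back from $H^i(\Spec \kb,\Lambda) = 0$. The relation
$N([\eta] - [x_0]) = 0$ gives the result.
\end{proof}

\begin{thm} \label{thm:Z}
Let $X$ and $N$ be as in Proposition~\ref{prop:killed}. Let
$\sY_d \to \dots \to \sY_0$ be an $H$-tower with $C(\sY_d)^H = C(X)$, and set
$Z = \sY_{d,\kb}/H$. Then $Z$ is connected, and
\begin{equation} \label{eq:bounded}
 N \cdot H^i(Z,\ZZ/p^n) = 0 \qquad \textrm{for all } i, n > 0.
\end{equation}
In particular, $Z$ is acyclic if $p \nmid N$.
\end{thm}

\begin{proof}
Connectedness holds because nodal curves are proper with connected fibres. Let
$\beta \in H^i(Z,\Lambda)$ with $i > 0$. We regard it as a class on the special
fibre of the model $\sY_d/H$ of $C(X)$. By Proposition~\ref{prop:killed},
$N\beta$ vanishes on $W_\kb$ for some modification $W \to \sY_d/H$.

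By Proposition~\ref{prop:cofinal}, there is an acyclic equivariant modification
$T' \to \sY_d$ on which the rational map $\sY_d \dashrightarrow W$ is defined.
The morphism $T' \to W$ is $H$-invariant, so $N\beta$ vanishes on $T'_\kb/H$.
But $T'_\kb/H \to Z$ is acyclic, so $N\beta = 0$.
\end{proof}

\section{Galois fixed points} \label{sec:fixed}

Throughout this section we assume:
\begin{enumerate}
 \item[$(\ast)$] $K$ is perfectoid with divisible value group, and $k$ is
 either algebraically closed or algebraic over $\FF_p$.
\end{enumerate}
This has the following consequences.
\begin{enumerate}
 \item[(In)] The inertia group $P = \ker(G_K \to \Gal(\kb/k))$ is a pro-$p$
 group, because the value group is divisible.
 \item[(Pr)] Every surjection from a profinite group to $G_K$ has a continuous
 homomorphic section. Indeed, $G_K$ is the absolute Galois group of the tilt,
 \cite[Thm.3.7]{Sch12}, so $\mathrm{cd}_p\, G_K \leq 1$. For $\ell \neq p$ we
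 have $\mathrm{cd}_\ell\, G_K = \mathrm{cd}_\ell \Gal(\kb/k) \leq 1$ by (In).
 Now apply \cite[I, \S 5.9]{Ser}.
 \item[(Tr)] For every finite extension $K'/K$ and real number $R > 1$, there
 is $\theta \in K'$ with $\Tr_{K'/K}\theta = 1$ and $|\theta| \leq R$. This
 follows from the equality $\Tr(\m_{K'}) = \m_K$, which is almost purity for
 fields, \cite[\S 6.6]{GR03}.
\end{enumerate}

\begin{defn}
A \emph{Galois action} on a projective scheme over $\OO$ (resp. $\kb$) is a
semilinear action of $G_K$ obtained by base change from a semilinear action of
$\Gal(K'/K)$ on a projective scheme over the valuation ring (resp. residue
field) of a finite Galois extension $K'/K$.
\end{defn}

A Galois action induces an action of $G_K$ on $\OO$-points and on $\kb$-points.
We are always free to enlarge $K'$.

\subsection{Fixed points in the special fibre}

\begin{prop} \label{prop:fixed}
Let $Z$ be a connected projective $\kb$-scheme with a Galois action, satisfying
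\eqref{eq:bounded} for some $N \geq 1$. Then $G_K$ fixes a point of $Z(\kb)$ in
each of the following cases.
\begin{enumerate}
 \item $k$ is algebraically closed.
 \item $Z$ is acyclic.
 \item $G_K$ is a pro-$\ell$ group for some prime $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
The complex $R\varprojlim_n R\Gamma(Z,\ZZ/p^n)$ is perfect over $\ZZ_p$, with
reduction $R\Gamma(Z,\FF_p)$. Its $H^0$ is $\ZZ_p$, and its other cohomology
groups are killed by $N$. So the alternating trace on $H^*(Z,\FF_p)$ of any
endomorphism of $Z$ is $1$. For the identity, this gives
$\chi(Z) \equiv 1 \bmod p$, in the notation of the appendix. If $Z$ is the base
change of a scheme $Z_1$ over a finite field $k_1$, then the trace formula
modulo $p$, \cite[Fonctions $L$ mod $\ell^n$, Thm.4.1]{SGA45}, gives
\begin{equation} \label{eq:count}
 \# Z_1(k_1) \equiv 1 \mod p.
\end{equation}

(1) Here $G_K = P$ acts $\kb$-linearly through a finite $p$-group. By
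Lemma~\ref{lemm:smith} we have $\chi(Z^P) \equiv 1 \bmod p$, so $Z^P$ is
nonempty. In the remaining cases we can therefore assume that $k$ is algebraic
over $\FF_p$.

(2) By Lemma~\ref{lemm:smith}, $Z^P$ is acyclic. The action of $G_K/P$ descends
$Z^P$ to a projective $k$-scheme, which is defined over a finite subfield of
$k$. By \eqref{eq:count} applied to $Z^P$, this scheme has a rational point.

(3) If $\ell \neq p$ then $P$ is trivial. So $Z$ itself descends to $k$, and we
conclude by \eqref{eq:count}. Suppose that $\ell = p$. The semilinear action of
the $p$-group $\Gal(K'/K)$ descends to a scheme $Z_1$ over a finite subfield
$k_1$ of the residue field of $K'$. This group acts on $Z_1(k_1)$, and has a
fixed point by \eqref{eq:count}.
\end{proof}

\subsection{Lifting fixed points}

\begin{lemma} \label{lemm:disc}
Let $K'/K$ be a finite Galois extension with group $G$, valuation ring $\OO'$
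and maximal ideal $\m'$. Suppose that $G$ acts on the set $\m'$ by
\[ \sigma * z = \varphi_\sigma(\sigma z), \qquad \varphi_\sigma \in \OO'[[T]]. \]
Then this action has a fixed point.
\end{lemma}

\begin{proof}
For $z \in \m'$ put $r(z) = \max_\sigma |\sigma * z - z| < 1$. We claim that if
$r = r(z) > 0$, there is $w \in \m'$ with
\[ |w - z| \leq r^{3/4}, \qquad r(w) \leq r^{3/2}. \]
Iterating the claim gives a Cauchy sequence whose limit is a fixed point.

Translation by $z$ preserves the form of the action, so assume that $z = 0$.
Write $O(s)$ for an element of absolute value at most $s$. Then
\[ \sigma * w = c_\sigma + a_\sigma \sigma(w) + O(|w|^2), \qquad
 |c_\sigma| \leq r, \quad |a_\sigma| \leq 1. \]
Since $c_{\sigma\tau} = \sigma * c_\tau$, we have
$a_\sigma\sigma(c_\tau) = c_{\sigma\tau} - c_\sigma + O(r^2)$. By (Tr), choose
$\theta$ of trace one with $|\theta| \leq r^{-1/4}$, and set
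$w = \sum_\tau \tau(\theta)c_\tau$. Then $|w| \leq r^{3/4}$, and
\[ a_\sigma\sigma(w)
 = \sum_\tau \sigma\tau(\theta)(c_{\sigma\tau} - c_\sigma) + O(r^{7/4})
 = w - c_\sigma + O(r^{7/4}). \]
Hence $\sigma * w = w + O(r^{3/2})$.
\end{proof}

\begin{prop} \label{prop:lift}
Let $\sC \to \Spec \OO$ be a nodal curve with a Galois action. Every fixed
point $y \in \sC(\kb)$ is the reduction of a fixed point of $\sC(\OO)$.
\end{prop}

\begin{proof}
Let $B \subseteq \sC(\OO)$ be the set of points reducing to $y$. It is stable
under $G_K$. Choose $K'$ such that the action descends to a curve $\sC'$ over
$\OO'$ on which $y$ is a rational point. Let $R$ be the henselian local ring of
$\sC'$ at $y$. The action gives ring automorphisms $f \mapsto f_\sigma$ of $R$,
depending only on the image of $\sigma$ in $\Gal(K'/K)$, such that
\[ f(\sigma b) = \sigma(f_\sigma(b)) \qquad (f \in R,\ b \in B). \]

\textit{The smooth case.} An \'etale coordinate $t$ vanishing at $y$ identifies
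the $\OO'$-points of $B$ with $\m'$. Each $t_\sigma$ has an expansion in
$\OO'[[t]]$, so Lemma~\ref{lemm:disc} applies.

If $y$ is a node, then after enlarging $K'$, the ring $R$ is the henselisation
of $\OO'[u,v]/(uv-a)$ at $(\m',u,v)$, for some $a \in \m'$.

\textit{The case $a = 0$.} The point $u = v = 0$ is the only element of $B$
which is singular on the generic fibre, so it is fixed.

\textit{The case $a \neq 0$.} Now $B = \{u \in C : |a| < |u| < 1\}$. Every
element of $R$ has an expansion
\[ \sum_{n \geq 0} f_nu^n + \sum_{n > 0} f_{-n}v^n, \qquad f_n \in \OO', \]
where $v = a/u$. The elements $u_\sigma, v_\sigma$ generate the maximal ideal
of $R/\m'R$, and their product is $\sigma^{-1}(a)$. So modulo $\m'$, the
constant term of $u_\sigma$ vanishes, and its linear term is a nonzero multiple
of $u$ or of $v$.

Since $u_\sigma$ has no zeros on $B$, the theory of Newton polygons shows that
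a single monomial of its expansion strictly dominates all the others at every
point of $B$. If the coefficient of $u$ is a unit, letting $|u|$ tend to $1$
shows that the dominant monomial is the one in $u$. The same argument applies
to $v$. Thus on $B$ we have
\[ u_\sigma = cu(1+h) \quad \textrm{or} \quad u_\sigma = cv(1+h),
 \qquad c \in \OO'^\times, \quad |h| < 1. \]

Choose $\varpi \in K$ with $|\varpi|^2 = |a|$, and set $w = u/\varpi$. By the
above, the circle $|w| = 1$ is stable under $G_K$, and the action on it reduces
to an action on $\kb^\times$ of the form
\[ \overline{w} \mapsto c_\sigma \cdot \sigma(\overline{w})^{\pm 1},
 \qquad c_\sigma \in \kb^\times. \]
We claim that the latter has a fixed point. It extends to a Galois action on
$\PP^1_\kb$, which has a fixed point by Proposition~\ref{prop:fixed}(2). If
some exponent is $-1$, this point is neither $0$ nor $\infty$. If all exponents
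are $+1$, then $(c_\sigma)$ is a cocycle. It is trivial on $P$, by (In) and
because $\kb^\times$ has no $p$-torsion. So it is a coboundary by Hilbert's
Theorem~90, and the claim follows.

Enlarge $K'$ so that this fixed point lifts to $w_0 \in \OO'^\times$. The set
of points of $B$ with $z = w - w_0 \in \m'$ is stable under $\Gal(K'/K)$. Each
$u_\sigma/\varpi$ is a Laurent series in $w$ whose coefficients are integral
and tend to zero, so it has an expansion in $\OO'[[z]]$. We conclude by
Lemma~\ref{lemm:disc}.
\end{proof}

\section{Rational points} \label{sec:proofs}

We need de Jong's equivariant alteration theorem over a valuation ring. In
characteristic zero it reads as follows.

\begin{thm}[{\cite[Thm.5.9]{dJ97}, \cite[Lem.9.2]{Ber99}}] \label{thm:dJ}
Suppose that $K$ is complete, and let $X$ be a geometrically integral
projective $K$-variety of dimension $d$. Then there exist
\begin{enumerate}
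 \item a finite Galois extension $L/K$, and a sequence
 $Y_d \to \dots \to Y_0 = \Spec \OO_L$ of nodal curves with smooth generic
 fibres,
 \item an $\OO_K$-linear action of a finite group $\Delta$ on this sequence,
 faithful on $Y_d$,
 \item a dominant $\Delta$-invariant $K$-morphism
 $Y_d \otimes_{\OO_L} L \to X$ which identifies $K(X)$ with the
 $\Delta$-invariants of the function field of $Y_d$.
\end{enumerate}
\end{thm}

\begin{constr} \label{cons:Z}
Keep this notation. Since $K$ is algebraically closed in $K(X)$, the
homomorphism $\Delta \to \Gal(L/K)$ is surjective. Let $H$ be its kernel.
Comparing degrees shows that the $H$-invariants of the function field of $Y_d$
are $L(X)$. So the schemes $\sY_i = Y_i \otimes_{\OO_L} \OO$ form an $H$-tower
with $C(\sY_d)^H = C(X)$.

The profinite group $\widetilde{\Delta} = \Delta \times_{\Gal(L/K)} G_K$ acts
semilinearly on this tower. Therefore $G_K = \widetilde{\Delta}/H$ has a Galois
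action on
\[ Z := \sY_{d,\kb}/H. \]
\end{constr}

\begin{prop} \label{prop:criterion}
Assume $(\ast)$. If $G_K$ fixes a point of $Z(\kb)$, then
$X(K) \neq \varnothing$.
\end{prop}

\begin{proof}
Choose $y \in \sY_d(\kb)$ over the fixed point, and let $y_i$ be its image in
$\sY_i(\kb)$. The orbit $Hy$ is stable under $\widetilde{\Delta}$, so the
stabiliser of $y$ in $\widetilde{\Delta}$ surjects onto $G_K$. By (Pr), this
surjection has a continuous section $\rho$. The component $G_K \to \Delta$ of
$\rho$ has open kernel. So $\rho$ defines compatible Galois actions on the
$\sY_i$, which fix the $y_i$.

We construct fixed points $s_i \in \sY_i(\OO)$ reducing to $y_i$ by induction,
starting with the identity $s_0$. Given $s_{i-1}$, the pullback of
$\sY_i \to \sY_{i-1}$ along $s_{i-1}$ is a nodal curve over $\OO$ with a Galois
action, and $y_i$ is a fixed point of its special fibre.
Proposition~\ref{prop:lift} provides $s_i$.

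The map $\sY_d(\OO) \to X(C)$ is equivariant with respect to
$\widetilde{\Delta} \to G_K$. Hence the image of $s_d$ lies in
$X(C)^{G_K} = X(K)$.
\end{proof}

\begin{rema} \label{rema:complete}
If $X$ is smooth over a pre-perfectoid field $K$ with completion $\widehat{K}$,
then $X(\widehat{K}) \neq \varnothing$ implies $X(K) \neq \varnothing$. Indeed,
choose \'etale coordinates over $K$ near a $\widehat{K}$-point. By the implicit
function theorem there is a nearby $\widehat{K}$-point whose coordinates lie in
$K$. It is separable algebraic over $K$, and the henselian field $K$ is
separably closed in $\widehat{K}$.
\end{rema}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The maximal tame extension of $K$ is pre-perfectoid. Its residue field is
algebraically closed and its value group is divisible, because $k$ is perfect
and the value group of $K$ is $p$-divisible. By Remark~\ref{rema:complete} it
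suffices to find a point over its completion. So we can assume $(\ast)$, with
$k$ algebraically closed.

The scheme $Z$ of Construction~\ref{cons:Z} is connected and satisfies
\eqref{eq:bounded}, by Theorem~\ref{thm:Z}. It has a fixed point by
Proposition~\ref{prop:fixed}(1). So $X(K) \neq \varnothing$ by
Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) Let $\ell$ be a prime, and $K_\ell$ the fixed field of an $\ell$-Sylow
subgroup of $G_K$. Its completion satisfies $(\ast)$ and has pro-$\ell$ Galois
group. By Theorem~\ref{thm:Z}, Proposition~\ref{prop:fixed}(3),
Proposition~\ref{prop:criterion} and Remark~\ref{rema:complete}, we have
$X(K_\ell) \neq \varnothing$. So for every $\ell$, the variety $X$ has a closed
point of degree prime to $\ell$.

(2) We can assume that $K$ is complete. By Theorem~\ref{thm:Z} the scheme $Z$
is acyclic, so Proposition~\ref{prop:fixed}(2) and
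Proposition~\ref{prop:criterion} apply.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The fields in (1) are algebraic over $\QQ_p(p^{1/p^\infty})$ or
$\QQ_p(\mu_{p^\infty})$, so they are pre-perfectoid. They have value group
$\QQ$ and residue field $\overline{\FF}_p$, so Theorem~\ref{thm:A} applies.

For (2), the variety is defined over a finite extension of $\QQ_p^\nr$ inside
$\QQ_p^\ab$, so its index is a power of $p$ by \cite{ELW15}. Finite tame
extensions of $\QQ_p^\ab$ have degree prime to $p$, so the index is prime to
$p$ by Theorem~\ref{thm:A}.

For (3), apply Theorem~\ref{thm:B}(2) to $\QQ_p(p^{1/\infty})$.
\end{proof}

\begin{rema} \label{rema:limits}
The tame extension in Theorem~\ref{thm:A} cannot be dropped. For odd $p$, a
conic without points over $\QQ_p$ has none over $\QQ_p(p^{1/p^\infty})$.

The other restrictions come from Proposition~\ref{prop:fixed}. Over $\QQ_p^\ab$
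we would also need fixed points for tame inertia, and acyclicity does not
provide them. For example, a supersingular elliptic curve is acyclic, and has
translations of order prime to $p$. In Theorem~\ref{thm:B}(2), we need to know
the Frobenius trace on the cohomology of $Z^P$. When $p \mid N$,
Lemma~\ref{lemm:smith} gives us only its Euler characteristic modulo $p$.
\end{rema}

\appendix

\section{Smith theory in characteristic $p$}

The two lemmas below are classical in topology, where they are due to Smith and
Floyd, cf.~\cite[Ch.III]{Bre72}. We include proofs because our coefficients
have the same characteristic as the base field.

Let $V$ be a projective $\kb$-scheme. The cohomology of a constructible
$\FF_p$-sheaf on $V$ is finite, and vanishes in large degrees,
\cite[X, XIV]{SGA4}. Put $h^i(V) = \dim H^i(V,\FF_p)$ and
$\chi(V) = \sum (-1)^ih^i(V)$. Group actions are $\kb$-linear, and fixed loci
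carry the reduced structure.

\begin{lemma} \label{lemm:smith}
Let a finite $p$-group $Q$ act on $V$. Then
\[ \chi(V^Q) \equiv \chi(V) \bmod p, \qquad
 \sum_i h^i(V^Q) \leq \sum_i h^i(V). \]
In particular, if $V$ is acyclic then so is $V^Q$.
\end{lemma}

\begin{proof}
By induction using a central subgroup, we can assume that
$Q = \langle \sigma \rangle$ has order $p$. Let $\sA$ be the direct image of
$\FF_p$ on $V/Q$, and put $\tau = \sigma - 1$. Let $\iota: V^Q \to V/Q$ be the
natural morphism, and $j: U \to V/Q$ the complement of its image. The stalks of
$\sA$ are $\FF_p[\tau]/\tau^p$ on $U$, and $\FF_p$ elsewhere.

The kernel $j_!j^*\sA$ of $\sA \to \iota_*\FF_p$ is filtered by the images of
the powers of $\tau$, with $p$ graded pieces isomorphic to $j_!\FF_p$. This
gives the congruence.

On stalks one checks the exactness of
\begin{gather*}
 0 \to \tau^{p-1}\sA \to \sA \to \tau\sA \oplus \iota_*\FF_p \to 0, \\
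 0 \to \tau\sA \to \sA \to \tau^{p-1}\sA \oplus \iota_*\FF_p \to 0.
\end{gather*}
Let $a_i$ and $b_i$ be the dimensions of $H^i(\tau\sA)$ and
$H^i(\tau^{p-1}\sA)$. The long exact sequences give
\[ h^i(V^Q) + a_i \leq h^i(V) + b_{i+1}, \qquad
   h^i(V^Q) + b_i \leq h^i(V) + a_{i+1}. \]
Adding these over all $i$ gives the inequality. If $V$ is acyclic, then $V^Q$
is nonempty by the congruence, and hence acyclic by the inequality.
\end{proof}

\begin{lemma} \label{lemm:quot}
If a finite group $H$ acts on $V$ and $V$ is acyclic, then $V/H$ is acyclic.
\end{lemma}

\begin{proof}
First let $H = Q$ have order $p$, and keep the above notation. Since $V$ and
$V^Q$ are acyclic, $j_!j^*\sA$ has no cohomology. Suppose that $j_!\FF_p$ has
nonzero cohomology, with top degree $n$. The filtration by powers of $\tau$
shows that $H^n(j_!j^*\sA) \to H^n(j_!\FF_p)$ is surjective, which is a
contradiction. So $H^*(V/Q,\FF_p) = H^*(V^Q,\FF_p)$, and $V/Q$ is acyclic. The
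case of a $p$-group follows by induction.

In general, let $Q \subseteq H$ be a $p$-Sylow subgroup and $q: V \to V/H$ the
quotient map. Averaging over $H/Q$ shows that $\FF_p = (q_*\FF_p)^H$ is a
direct summand of $(q_*\FF_p)^Q$. The latter is the direct image of $\FF_p$
from $V/Q$. Hence $H^*(V/H,\FF_p)$ is a summand of $H^*(V/Q,\FF_p)$.
\end{proof}

\end{document}
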